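\documentclass[11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newcommand{\R}{{\bf R}}
\newcommand{\M}{{\bf M}}
\newcommand{\D}{{\bf D}}
\newcommand{\Hy}{{\bf H}}
\newcommand{\U}{\mathcal U}
\newcommand{\tr}{\mathfrak u}
\newcommand{\e}{\varepsilon}
\newcommand{\rmax}{\operatorname{rmax}}

\begin{document}

\title[Liouville theorems in negative curvature]{\bf Yau's Liouville theorem for the Laplace and heat equations on a negatively curved three-manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a complete metric on $\R^3$ with sectional curvature at most $-1$ for which every positive harmonic function is constant. Thus the Martin boundary of such a manifold can be a single point in the lowest dimension not excluded by uniformization. The metric can be prescribed on any ball. On the same manifold, every positive eternal solution of the heat equation with subexponential growth in time at one point is constant, and so is every bounded ancient solution.
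\end{abstract}
\maketitle

\section{\bf Introduction and main results}

Three theorems frame much of what is known about the effect of curvature on positive solutions of the Laplace and heat equations. We write $K$ for the sectional curvature and $d(x)$ for the distance to a fixed point.

\medskip
{\it {\bf Theorem} (Yau [Y]). On a complete manifold with nonnegative Ricci curvature, every positive harmonic function is constant.}

\medskip
{\it {\bf Theorem} (Souplet--Zhang [SZ]). On a complete noncompact manifold with nonnegative Ricci curvature, every positive eternal solution of the heat equation with $u(x,t)=e^{o(d(x)+\sqrt{|t|})}$ is constant.}

\medskip
{\it {\bf Theorem} (Anderson--Schoen [AS]). If a complete simply connected manifold satisfies $-b^2\le K\le-1$, then its Martin boundary is its sphere at infinity.}
\medskip

The third theorem gives one minimal positive harmonic function for each direction. It is natural to expect that the upper bound $K\le-1$ alone is enough to destroy the Liouville property. Greene and Wu [GW] conjectured, under an even weaker upper bound, that there is always a nonconstant \emph{bounded} harmonic function.

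The evidence for this is considerable. In dimension two it follows from uniformization; see [N] for sharp results. Anderson [A] and Sullivan [S] solved the Dirichlet problem at infinity for pinched curvature. Hsu [H] weakened the lower bound to $K\ge-Ce^{\lambda d(x)}$ with $\lambda<2$, and Ji [J] identified the Martin boundary when $\lambda<2/3$. With no lower bound, Ancona [An] and Borb\'ely [Bo] found three-manifolds on which the Dirichlet problem is not solvable. Those examples still carry many bounded harmonic functions; see [ATU]. Nonamenable Liouville spaces exist without the curvature hypothesis (see [BK]), and the analogous question for bounded holomorphic functions has a negative answer in high dimension [O].

We show that in dimension three the bound $K\le-1$ is compatible with the full conclusion of Yau's theorem. By a \emph{Hadamard manifold} we shall always mean a smooth, complete, simply connected three-manifold with $K\le-1$.

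\begin{theorem}
There is a Hadamard manifold $\M$ on which every positive harmonic function is constant. Any given closed geodesic ball of any Hadamard manifold can be required to be a geodesic ball of $\M$.
\end{theorem}

Equivalently, the Green function of $\M$ satisfies $G(x,y)/G(x_0,y)\to1$ as $y\to\infty$ in any manner. The theorem contradicts the Greene--Wu conjecture, but it says much more. To exclude bounded harmonic functions, two Poisson kernels must become close on average. To exclude positive ones, they must become close at \emph{every} boundary point, however unlikely Brownian motion is to go there.

The parabolic Liouville theorem can be made to hold too, under weaker growth conditions than those of [SZ].

\begin{theorem}
The manifold $\M$ in Theorem 1.1 can be chosen so that the following hold for positive solutions $u$ of the heat equation and any $x_0\in\M$.

(a) If $u$ is eternal and $u(x_0,t)\le e^{o(|t|)}$ as $|t|\to\infty$, then $u$ is constant.

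(b) If $u$ is ancient, $u(x_0,t)\le e^{o(|t|)}$ as $t\to-\infty$, and $u(x,t_0)\le e^{o(d(x))}$ for one time $t_0$, then $u$ is constant. In particular, bounded ancient solutions are constant.
\end{theorem}

{\it Remark 1.1.} The dimension cannot be lowered. The growth condition in (a) cannot be relaxed to $e^{\e|t|}$, because for every $\sigma>0$ there is a positive solution of $\Delta h=\sigma h$, and $e^{\sigma t}h$ is an eternal solution. By Hsu's theorem, the curvature of $\M$ must be very far from bounded below. Our proof gives no estimate of its size.

\medskip
{\it Remark 1.2.} Here is the mechanism. Start red and blue Brownian particles at two points a distance $w$ apart. A steep convex warping function can steer them, but it never brings them closer. We use it to \emph{fold} the configuration, so that half of the blue mass lies on each side of the red. A diffusion of size $\lambda$ then moves the red mass towards one half or the other by about $\lambda$, at a cost of order $\lambda^2$. Next we \emph{slice}: the new red--blue pairs are sent into separate sectors, in each of which a branched cover starts the process again. The seams between sectors would support unwanted positive harmonic functions. We neutralize them by making the seams very narrow where the red and blue masses pass, and wide elsewhere.

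\medskip
Steering Brownian motion by a convex warping function [BO] over the hyperbolic plane is the idea of [An] and [Bo]. Our branched covers are modelled on those of Gromov and Thurston [GT], and Lemma 2.8 is a version of the warping deformation of Farrell and Jones [FJ]. The use of Bernstein's theorem for ancient solutions follows Lin and Zhang [LZ].

\section{\bf Proof of Theorems 1.1 and 1.2}

We first prove Theorem 1.1, in five steps. We freely use Moser's Harnack inequality and the compactness it gives. We also use Carleson's estimate [CFMS]: near a Lipschitz boundary portion on which it vanishes, a positive harmonic function is at most a constant times its value at a nearby interior point.

\medskip
{\bf Proof of Theorem 1.1.}

\medskip
{\bf Step 1. Notation.}
Fix a smooth convex function $\psi$ with $\psi(s)=0$ for $s\le0$, $\psi(s)>0$ for $s>0$, and $\psi(s)=s-1$ for $s\ge2$. For $a>0$ put
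\[
\rmax(a,b)=a+\tfrac a2\,\psi(2b/a-1).
\]
This function is smooth, convex, homogeneous and nondecreasing in each variable. It equals $a$ if $b\le a/2$, and $b$ if $b\ge3a/2$.

\emph{Stacks.} Let $(\D,g_0)$ be the Klein disc model of $\Hy^2$, with coordinates $\xi=(\xi_1,\xi_2)$. A \emph{stack} is a metric
\begin{equation}\label{stack}
g_\Phi=g_0+\phi^2dz^2,\qquad \phi=\frac{\Phi(\xi,z)}{\sqrt{1-|\xi|^2}},
\end{equation}
where $\Phi>0$ is smooth, and convex in $\xi$. The sheets $\{z=\text{const}\}$ are totally geodesic. The curvature operator is therefore block diagonal, with blocks $-1$ and $-\nabla^2\phi/\phi$, the Hessian being taken in the sheet. Now
\[
\nabla^2\phi-\phi g_0=(1-|\xi|^2)^{-1/2}D^2_\xi\Phi .
\]
So the convexity does not depend on the choice of Klein coordinates, and it gives $K\le-1$. No condition is needed on the dependence on $z$.

We also use Fermi coordinates $(x,r)$, in which
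\[
\xi_1=\tanh r,\qquad \xi_2=\tanh x/\cosh r,\qquad g_0=dx^2+\cosh^2x\,dr^2 .
\]
Each of the choices $\Phi=1$, $\Phi=1-\xi_2$ and $\Phi=\xi_1$ gives $\Hy^3$. The second is the upper half-space. In the third, $\xi_1>0$ and $z\in\R/2\pi{\bf Z}$, and we get cylindrical coordinates
\begin{equation}\label{cyl}
dx^2+\cosh^2x\,(dr^2+\sinh^2r\,dz^2).
\end{equation}
Here $(\xi_1\cos z,\xi_2,\xi_1\sin z)$ are Klein coordinates on $\Hy^3$.

\emph{Models.} A \emph{model of width} $\eta$ is a Hadamard manifold $M$ with a specified isometric copy of the slab $\{|\xi_1\sin z|<\eta\}$ of \eqref{cyl}. Its \emph{axis} is the geodesic $r=0$, parametrized by $x$. The totally geodesic planes $\xi_1\sin z=\pm\eta/2$ cut off two convex half-spaces $M^\pm$.

Let $\U(M)$ be the set of restrictions to the axis of nonnegative harmonic functions on $M$. Define $\U_\eta\supset\U(M)$ in the same way from the tube $\{\xi_1<\eta/2\}$. These are closed convex cones. Their members satisfy $|U'|\le CU$ on compact intervals, with $C$ depending only on $\eta$ and the interval. For $w\ge0$ set
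\[
\gamma(w)=\inf_M\ \sup_{U}\frac{U(0)}{U(w)},\qquad
\gamma^*(w)=\inf_M\ \sup_{U}\frac{2U(0)}{U(w)+U(-w)},
\]
where $M$ ranges over all models and $U$ over the nonzero members of $\U(M)$. Taking $M=\Hy^3$ shows that $1\le\gamma(w)\le e^{2w}$.

The axis of a model can be translated or reversed, after decreasing $\eta$. Hence, if $c>\gamma(|x_0-x_0'|)$, some model satisfies
\begin{equation}\label{open}
U(x)<cU(x')\quad\text{for all nonzero }U\in\U(M)\text{ and all }(x,x')\text{ near }(x_0,x_0').
\end{equation}
In particular $\gamma$ is upper semicontinuous. Our main task is to prove $\gamma\equiv1$.

\emph{Traces.} Let $u\ge0$ be harmonic on a domain $\Omega$ with base point $o$. Suppose a smooth piece of $\partial\Omega$ is $\{t=0\}$ in coordinates $(t,\varsigma)$, with $t<0$ in $\Omega$. The measures $u(t,\varsigma)d\varsigma$ are locally bounded by a multiple of $u(o)$, and they converge vaguely as $t\uparrow0$. The limit is the \emph{trace} $\tr$, which we write as a generalized function. Locally uniform convergence in $\Omega$ implies vague convergence of traces.

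\emph{Attainable conditions.} An \emph{extension} of $\Omega$ is a Hadamard manifold obtained by changing the ambient manifold outside $\Omega$. Consider a condition defining a closed cone of nonnegative harmonic functions on $\Omega$. We call it \emph{attainable} if there are extensions $M_j$ such that every subsequential limit on $\Omega$ of positive harmonic functions $u_j$ on $M_j$ satisfies it.

By compactness this means the following. Given a compact subset of $\Omega$ and $\e>0$, there is an extension on which every positive harmonic function with $u(o)=1$ is $\e$-close, on that subset, to a member of the cone. Thus we have a \emph{diagonal principle}: if cones $\mathcal K_j$ are attainable on domains containing $\Omega$, then any closed condition satisfied by all limits on $\Omega$ of functions $u_j\in\mathcal K_j$ is attainable.

\emph{Making models.} The extensions in Steps 2--4 are obtained by increasing $\Phi$ and then replacing some half-spaces that stay away from the sheets $z\in\pi{\bf Z}$. Suppose we start from $\Hy^3$. Suppose also that on the extension all positive harmonic functions satisfy $u(p)\le\sum c_iu(q_i)$, for certain points of the geodesic $\xi_1=z=0$.

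Replace $\Phi$ by $\chi(z)\Phi_0+(1-\chi(z))\Phi$. Here $\Phi_0=1$ and $\chi$ is a cut-off function equal to $1$ near $z=0$. In the cylindrical case we take $\Phi_0=\xi_1$ and $\chi=1$ near both $z=0$ and $z=\pi$. The result is a model with that geodesic as axis. As the support of $\chi$ shrinks, the metrics converge boundedly and almost everywhere on compact sets. Normalized positive harmonic functions therefore subconverge to harmonic functions of the original metric. So \emph{the inequality holds on some model, with constants arbitrarily close to the $c_i$.}

\medskip
{\bf Step 2. Transport of traces.}
Consider a family of metrics on $(-\delta,T)\times\Sigma$ that all agree for $t\le0$, where $\{t<0\}$ is part of a fixed domain $\Omega$. To each metric is attached a function $\kappa(t)\ge1$, equal to $1$ for $t\le0$. We allow two forms:
\begin{itemize}
\item[(i)] $E^2dt^2+G^2dy^2+\phi^2dz^2$. Here $E,G$ are fixed smooth positive functions of $(t,y)$. Locally uniformly in $(y,z)$, $\phi$ is comparable to $\kappa$ and its $(y,z)$-derivatives of order at most two are $O(\kappa)$.
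\item[(ii)] $dt^2+\kappa(t)h_t$, with $\Sigma$ closed and $h_t$ a fixed smooth family.
\end{itemize}
Put
\[
\tau=\int_0^T\frac1{\kappa(s)}\int_{-\delta}^s\kappa(t)\,dt\,ds .
\]

\begin{lemma}\label{transport}
Given a compact set $Q\subset\Sigma$ and $f\in C^2_c(\Sigma)$, there is a constant $C$, which remains valid when $T$ is decreased, with the following property. If $\tau\le1/C$ and $u\ge0$ is harmonic on $\Omega\cup\{t<T\}$, then for $0\le t\le T$
\[
\int_Qu(t,\cdot)\le Cu(o),\qquad\Big|\int_\Sigma\big(u(t,\cdot)-u(0,\cdot)\big)f\Big|\le C\tau\,u(o).
\]
At $t=T$ we mean the trace.
\end{lemma}

\begin{proof}
Write $\Delta u\,d\mathrm{vol}=[\partial_t(a\partial_tu)+\partial_i(b^{ij}\partial_ju)]\,dt\,d\varsigma$. In case (i), $a=G\phi/E$ and $b=\operatorname{diag}(E\phi/G,EG/\phi)$. In case (ii), $a=\kappa\sqrt{\det h_t}$ and $b=\sqrt{\det h_t}\,h_t^{-1}$. Let $\zeta(t)$ vanish near $-\delta$ and equal $1$ for $t\ge-\delta/2$. For $0<t_1<T$ set
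\[
v=\zeta(t)f(\varsigma)\int_{\max(t,0)}^{t_1}\frac{ds}{a(s,\varsigma)},\qquad W(t)=\int_{\max(t,0)}^T\frac{ds}{\kappa(s)}.
\]
Since $a\partial_tv=-f$ for $0<t<t_1$, Green's formula gives
\begin{equation}\label{green}
\int_\Sigma\big(u(t_1,\cdot)-u(0,\cdot)\big)f=-\iint_{t<t_1}u\,\mathcal E,\qquad
\mathcal E=\partial_i(b^{ij}\partial_jv)+{\bf 1}_{t<0}\,\partial_t(a\partial_tv).
\end{equation}
We have $|\mathcal E|\le C\kappa W$ and $\int\kappa W\,dt=\tau$. So the second assertion follows from the first, applied to the support of $f$.

For the first, take $f=\chi$. In case (ii) let $\chi=1$. In case (i) let $\chi$ be a product of translates and dilates of $(1-s^2)_+^4$ in $y$ and in $z$. Each factor satisfies $\chi''-C|\chi'|\ge-C'\chi$, and $|\partial b^{ii}|\le Cb^{ii}$. Hence $\mathcal E\ge-C\kappa W\chi$ in both cases. The function $m(t)=\int u(t,\cdot)\chi$ then satisfies
\[
m(t_1)\le m(0)+C\tau\sup_{t\le t_1}m(t).
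\]
As $m(t)\le Cu(o)$ for $t\le0$, the bound follows when $C\tau\le1/2$.
\end{proof}

Next let $\Phi$ be independent of $z\in I$, where $I$ is $\R$ or $\R/2\pi{\bf Z}$. Let $h(t,\xi)$ be smooth on $[0,1]\times\R^2$ and convex in $\xi$. Suppose the sets $C_t=\{\xi\in\D:h(t,\xi)<0\}$ are nonempty and increase with $t$. Let $\Gamma$ be an open arc of $\partial C_0$. Assume that the $g_0$-orthogonal trajectories of the curves $\partial C_t$ issuing from $\Gamma$ reach $\partial C_1$ inside $\D$, with $\partial_th<0$ along them. Call this a \emph{sweep}, and let $\Theta:\Gamma\to\partial C_1$ be the end point map. The metric need not be a stack deep inside $C_0\times I$.

\begin{lemma}\label{sweep}
There are convex functions $\Phi_n\ge\Phi$, equal to $\Phi$ on $C_0$, with the following property. If $u_n\ge0$ is $g_{\Phi_n}$-harmonic on $C_1\times I$ and $u_n\to u$ on $C_0\times I$, then $\tr_n(\Theta(\cdot),\cdot)\to\tr$ vaguely on $\Gamma\times I$.
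\end{lemma}

\begin{proof}
Put $\Phi_n=\Phi+n\int_0^1e^{ns}\psi(nh(s,\xi))\,ds$. Use coordinates $(t,y)$, where $y$ labels the trajectories. Then $h(s,\xi)=(t-s)H(s,t,y)$ with $H$ smooth and positive, so
\[
\Phi_n-\Phi=e^{nt}\int_0^{nt}e^{-\sigma}\psi\big(\sigma H(t-\sigma/n,t,y)\big)\,d\sigma .
\]
We are in case (i) with $\kappa=e^{nt}$ for $t\geq0$. Thus $\tau=O(1/n)$, and Lemma \ref{transport} applies.
\end{proof}

{\bf Step 3. Walls and slicing.}
A \emph{wall} is a surface $\ell\times I$, where $\ell$ is a geodesic of $\D$, near which and on one side of which the metric is a stack. On that side $\Phi$ is required to be bounded and smooth up to the ideal boundary. We choose coordinates in which this side is $\xi_1>0$, so that $(x,z)$ are coordinates on the wall. The domain $\Omega$ is the other side.

A trace is \emph{of class $\U$ over} $I'\subset I$ if $\int\tr(\cdot,z)\beta(z)dz\in\U$ whenever $0\le\beta\in C_c^\infty(I')$. This is a closed condition. By disintegration it means that $\tr=U_z(x)m(dz)$ over $I'$, with $U_z\in\U$ and $m$ a Radon measure. We omit $I'$ when $I'=I$.

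\begin{lemma}\label{wall}
Let $M_1,\dots,M_N$ be models of width $\eta$, and let $I_1,\dots,I_N\subset I$ be disjoint open sets. It is attainable that the trace on the wall is of class $\U_\eta$, and of class $\U(M_k)$ over $I_k$ for every $k$.
\end{lemma}

\begin{proof}
For a large integer $A$, replace $\Phi$ by $\rmax(\Phi,A\xi_1)$. This changes nothing for $\xi_1\le0$ and gives $A\xi_1$ for $\xi_1\ge C/A$. There the metric is \eqref{cyl} with the angle $\vartheta=Az$ in place of $z$. The set $\{\xi_1\sin\vartheta>\eta/2\}$ consists of hyperbolic half-spaces. Replace by $M_k^+$ each of them whose range of $z$ lies in $I_k$. Likewise use $M_k^-$ for the components of $\{\xi_1\sin\vartheta<-\eta/2\}$. The collars match, so we obtain a Hadamard manifold.

Let $u_A$ be positive harmonic functions on these manifolds that converge on $\Omega$, and let $\tr$ be the trace of the limit. For a small fixed $s$, Lemma \ref{transport} applies on $0\le r\le s$ with $\kappa=1+Ar$. Here $\tau\le C(s^2+A^{-1}\log A)$.

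Fix $0\le\beta\in C_c^\infty(I_k)$. Let $\widetilde M$ be the infinite cyclic cover of $M_k$ minus its axis, and put $z_j=2\pi j/A$. If $A$ is large and $z_j$ is near the support of $\beta$, a given compact subset of $\widetilde M$ embeds isometrically in our manifold by the map $\iota_j$ that adds $2\pi j$ to $\vartheta$. Set
\[
\bar u_A=\frac{2\pi}A\sum_j\beta(z_j)\,u_A\circ\iota_j .
\]
By the first bound of Lemma \ref{transport} at $r=s$ and Harnack's inequality, such sums are locally bounded on $\widetilde M$ uniformly in $A$. The deck transformation shifts $j$ by one and $\beta$ is uniformly continuous. So a subsequential limit $\bar u$ descends to a nonnegative harmonic function on $M_k$ minus the axis.

The mean $\bar u^\circ(r,x)$ of $\bar u$ over $\vartheta$ is the limit of $\int u_A(r,x,z)\beta(z)dz$. Hence for $f\in C_c^2(\R)$ and all small $s$,
\[
\Big|\int\bar u^\circ(s,x)f(x)\,dx-\iint\tr(x,z)f(x)\beta(z)\,dx\,dz\Big|\le Cs^2 .
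\]
The axis is polar, so $\bar u$ extends across it as a superharmonic function. A nonzero Riesz mass on the axis would make the first integral grow like $\log(1/s)$ for some $f\ge0$. Thus $\bar u$ is harmonic on $M_k$. Letting $s\to0$ shows that $\int\tr(\cdot,z)\beta(z)dz$ is its restriction to the axis.

For $\beta$ supported anywhere in $I$, the same argument applies with the tube $\{\xi_1<\eta/2\}$ in place of $M_k$.
\end{proof}

In the next two lemmas $I=\R/2\pi{\bf Z}$. We assume that $\Phi$ is independent of $z$ and has a positive lower bound on $\{\xi_1\ge-\delta\}$ for some $\delta>0$.

\begin{lemma}\label{slice}
Let $M_1,\dots,M_N$ be models of width $\eta$. Let $p_0>0$ and $p_1,\dots,p_N\ge0$ be smooth functions of $(x,z)$ with sum $1$, independent of $x$ near $x=+\infty$ and near $x=-\infty$. It is attainable that
\[
\tr=\sum_{k=0}^Np_k\tr_k ,
\]
where $\tr_0$ is of class $\U_\eta$ and, for $k\ge1$, $\tr_k$ is of class $\U(M_k)$ and $\tr_k\le C_N\tr_0$.
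\end{lemma}

\begin{proof}
Let $\beta_0=1$. Let $\beta_1,\dots,\beta_N\ge0$ be smooth functions on the circle, of mean $1$, supported in disjoint open arcs $I_k$. Put
\[
p(x,z,\zeta)=\sum_{k=0}^Np_k(x,z)\beta_k(\zeta)>0 .
\]
On the outer wall $\xi_1=1/2$, the coordinate $x$ is a function of $\xi_2$. So $p$ defines a smooth function $\tilde p(\xi_2,z,\zeta)$ for $|\xi_2|\le1$. Choose $b$ so that $b\xi_2^2+\log\tilde p$ is convex in $\xi_2$. On $\xi_1\ge-\delta$ define
\[
\Phi'(\xi,z,\zeta)=\rmax\big(\Phi,\ c\,e^{a\xi_1+b\xi_2^2}\,\tilde p\big),
\]
with $c$ so small that $\Phi'=\Phi$ for $-\delta\le\xi_1\le0$ and all $a>0$. This is convex in $\xi$. Let $\phi$ correspond to $\Phi'$ as in \eqref{stack}, and let $\bar\phi$ be its mean in $\zeta$. For large $a$ we have $\phi/\bar\phi=p$ on the outer wall.

Fix $a$, and use the stack with warping function $\phi_n=\phi(\xi,z,nz)$. Apply Lemma \ref{wall} on the outer wall, with the model $M_k$ over $\{z:nz\in I_k\}$. Let $u_n$ be harmonic on $\{\xi_1<1/2\}$, with $u_n(o)=1$ and with a trace $\tr_n$ as in that lemma.

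The metrics are uniformly equivalent, so a subsequence of the $u_n$ converges locally uniformly to some $\bar u$. The $\xi$-derivatives of $\phi_n$ are bounded uniformly in $n$. Hence a Hopf barrier independent of $z$ and $n$ gives a lower bound for the Poisson kernels of the regions $\{\xi_1<t\}$. It follows that $u_n$ is locally bounded in $L^1$ on the surfaces $\xi_1=t$, uniformly in $n$ and in $0\le t\le1/2$. We may thus assume that $\beta_k(nz)\tr_n\to\tr_k$. The limits have the properties in the statement, since $\beta_k(nz)$ is supported where $M_k$ was used.

We claim that $\bar u$ is harmonic for the stack $\bar\phi$, with trace $\sum p_k\tr_k$ on the outer wall. Let $v$ be smooth and compactly supported, and let it vanish on that wall. Let $\chi$ be the solution of $\partial_\zeta\chi=\phi/\bar\phi-1$ with mean zero, and put
\[
v_n=v+n^{-1}\chi(\xi,z,nz)\,\partial_zv .
\]
Write $\mathcal L_n=\operatorname{div}_0(\phi_n\nabla_0)+\partial_z(\phi_n^{-1}\partial_z)$, and let $\bar{\mathcal L}$ be the same operator for $\bar\phi$. Direct differentiation gives
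\[
\mathcal L_nv_n=\operatorname{div}_0(\phi\nabla_0v)+\partial_z(\bar\phi^{-1}\partial_zv)+\partial_\zeta\big[\phi^{-1}\partial_z(\chi\,\partial_zv)\big]+O(1/n),
\]
where the right side is evaluated at $\zeta=nz$ after differentiating. Apart from the error term, its mean in $\zeta$ is $\bar{\mathcal L}v$. Green's formula reads
\[
\int u_n\mathcal L_nv_n=\iint\tr_n\,\phi_n\,\partial_rv_n\,\frac{dx\,dz}{\cosh x}.
\]
By the $L^1$ bounds, the left side tends to $\int\bar u\,\bar{\mathcal L}v$. Since $\phi_n=\bar\phi\sum p_k\beta_k(nz)$ on the outer wall, the right side tends to the same boundary integral with $\bar\phi\,\partial_rv\sum p_k\tr_k$. This proves the claim.

Finally let $a\to\infty$. The stack $\bar\phi$ is of form (i) with $t=r$ and $\kappa=e^{a\tanh r}$, so $\tau=O(1/a)$. Lemma \ref{transport} carries the trace back to $\xi_1=0$. The $\tr_k$ stay locally bounded because $p_0>0$. The diagonal principle completes the proof.
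\end{proof}

Call $\nu\in C_c(\R)$ \emph{good} if there are finitely many models $M_k$ and measurable $q_k\ge0$ with sum $1$ such that
\begin{equation}\label{good}
\int Uq_k\nu\,dx<0\quad\text{for all nonzero }U\in\U(M_k)\text{ and all }k.
\end{equation}

\begin{lemma}\label{dom}
(a) Let $\nu=\nu^+-\nu^-\in C_c(\R)$ with $\nu^-\ne0$. Suppose there are a measure $\pi$ on $\R^2$ and a continuous function $c(x,x')>\gamma(|x-x'|)$ such that the first marginal of $\pi$ is $\nu^+$ and the second marginal of $c\pi$ is at most $\nu^-$. Then $\nu$ is good.

(b) Let $\nu(x,z)$ be continuous with compact support, and suppose every $\nu(\cdot,z)$ is good. Then $\iint\tr\,\nu\le0$ is attainable on the wall.
\end{lemma}

\begin{proof}
(a) The case $\nu^+=0$ is trivial. Otherwise, by \eqref{open} and compactness, we can split $\pi$ into finitely many nonzero pieces $\pi_k$ on each of which some model $M_k$ satisfies $U(x)<c(x,x')U(x')$. Let $\nu_k^+$ be the first marginal of $\pi_k$ and $\nu_k^-$ the second marginal of $c\pi_k$. Add what is left of $\nu^-$ to $\nu_1^-$. Then \eqref{good} holds with $q_k=\nu_k^\pm/\nu^\pm$ on $\{\nu^\pm>0\}$.

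(b) Let $\nu$ be supported in $Q\times I$, and let $J$ be a compact interval disjoint from the compact interval $Q$. By Harnack's inequality, \eqref{good} is stable under small $L^1$ perturbations on $Q$. So we may take the $q_k$ smooth and constant near $\pm\infty$, and one choice serves for all nearby $z$. We obtain a partition of unity $\chi_j(z)$, models $M_{jk}$ of a common width $\eta$, and functions $q_{jk}$ that work for all $z$ in the support of $\chi_j$.

Only now choose $\e>0$. Take $p_0(x)\in(0,1)$ equal to $\e$ on $Q$ and to $1/2$ on $J$, and put $p_{jk}=(1-p_0)\chi_jq_{jk}$. In Lemma \ref{slice}, the terms $p_{jk}\tr_{jk}$ contribute nonpositively to $\iint\tr\,\nu$. By Harnack's inequality for $\U_\eta$,
\[
\iint\tr\,\nu\le\e\iint\tr_0|\nu|\le C\e\iint_{J\times I}\tr_0\le2C\e\iint_{J\times I}\tr\le C'\e\,u(o),
\]
with $C'$ independent of $\e$. Let $\e\to0$.
\end{proof}

{\bf Step 4. Folding and diffusion.}

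\begin{lemma}\label{fold}
For $w>0$ we have $\gamma(w)\le\gamma^*(w)$.
\end{lemma}

\begin{proof}
Fix $c>\gamma^*(w)$, a model $M$ with $2U(0)\le c(U(w)+U(-w))$ on $\U(M)$, and a small $\sigma>0$. There are $\delta\in(0,1/4)$ and $C_0\geq1$ such that the functions $V(x)=U(x)+U(-x)$, $U\in\U(M)$, satisfy
\begin{equation}\label{V}
\begin{aligned}
V(x)&\le(c+\sigma)V(x')&&\text{if }|x|\le3\delta,\ |x'-w|\le3\delta,\\
V(x)&\le C_0V(x')&&\text{if }|x|,|x'|\le w+3 .
\end{aligned}
\end{equation}
We work in the stack $\Phi=1-\xi_2$, written as $y^{-2}(dr^2+dy^2+dz^2)$. In this proof only, $r$ denotes the horizontal coordinate of the upper half-plane. Let
\[
Y=e^{w+1},\qquad D=\{|r|<\lambda,\ 1<y<Y\},
\]
where $\lambda$ is small and will be chosen last.

\emph{The sweep.} Let $L_\pm$ be affine functions of $\xi$ with $\{L_\pm<0\}=\{\pm r<\lambda\}$. Let $L$ be affine, and negative exactly above the geodesic $\ell=\{r^2+y^2=(1-\lambda)^2\}$. For $0<\rho<\lambda/2$, the horodisc $\{y>1-\rho\}$ is defined by a convex quadratic function of $\xi$. Let $h_0$ be a smooth convex function, symmetric in $r$, obtained by rounding very slightly the maximum of $L_+$, $L_-$ and a small multiple of that quadratic. Then $\{h_0<0\}$ contains $D$, has the same vertical sides, and lies in the horodisc.

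The family $h=(1-t)h_0+tL$ defines a sweep of the arc $\Gamma=\{h_0=0,\ y<2Y\}$ onto part of $\ell$. Indeed, the sets $\{h<0\}$ increase, and $\partial_th<0$ on their boundaries. Outside an $O(\lambda)$-neighborhood of the point $(0,1)$ we have $h_0=L_\pm$ on the swept region. There the level curves are geodesics through the point $\{L_\pm=L=0\}$, and the trajectories are circles about it. The remaining trajectories are trapped between two such circles. With $\ell$ parametrized by arclength from its top, $\Theta$ is therefore odd under $r\mapsto-r$, and
\[
\Theta(\pm\lambda,y)=\pm\log y+O(\lambda),\qquad\Theta=O(\lambda)\ \text{on the bottom of }\Gamma .
\]
Apply Lemma \ref{sweep}, and Lemma \ref{wall} on $\ell\times\R$ with the single model $M$. It is attainable that the trace on $\Gamma\times\R$ has the form $U_z(\Theta)m(dz)$ with $U_z\in\U(M)$.

We shall compare two values of $u$ on the geodesic $r=z=0$. So we may symmetrize $u$ in $r$. We may also convolve it in $z$ with a bump function, which tends to a Dirac mass at the end. The trace becomes $V_z(\Theta)m(z)$, with $m$ smooth and $V_z(w)=1$.

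Now let $\rho\to0$. The domains are convex and the boundary values are locally bounded. By Carleson's estimate and the usual barriers, a limit $u$ on $D\times\R$ is locally bounded up to the boundary. It is at most $C_0m(z)$ on the bottom $y=1$. On the vertical sides it equals $F(y,z)m(z)$, where by \eqref{V}
\begin{equation}\label{F}
C_0^{-1}\le F\le C_0,\qquad F(y,z)\le(c+\sigma)F(y',z)\ \text{ if }\log y\le2\delta,\ |\log y'-w|\le2\delta .
\end{equation}
These estimates are invariant under translation in $z$. With Harnack's inequality they show that $u$ grows at most exponentially in $|z|$.

\emph{The comparison.} The function $u$ is annihilated by $(\partial_y^2-y^{-1}\partial_y)+\partial_r^2+\partial_z^2$. The diffusion with this generator has three independent components. Introduce the following notation:
\begin{itemize}
\item $q_s(y,y')$ is the density of the $y$-component, killed at $1$ and $Y$;
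\item $k_s^0(y)$ and $k_s^1(y)$ are the densities of the killing time at $1$ and at $Y$;
\item $S(s)$ is the probability that the $r$-component, started at $0$, stays in $(-\lambda,\lambda)$ up to time $s$;
\item $g_s(z)$ is the Gaussian kernel, and $P(s)=\int g_sm\,dz$.
\end{itemize}
Stop the diffusion on leaving $D\times\R$ or at a time $s_0\le1$. Optional stopping is justified by the growth bound, and gives
\begin{equation}\label{rep}
\begin{aligned}
u(0,y,0)={}&\int q_{s_0}(y,y')A(y')\,dy'+\int_0^{s_0}k^1_s(y)B_1(s)\,ds+\int_0^{s_0}k_s^0(y)B_0(s)\,ds\\
&+\int_0^{s_0}\!\!\int\Big[\int q_s(y,y')F(y',z)\,dy'\Big](-S'(s))\,g_s(z)m(z)\,dz\,ds .
\end{aligned}
\end{equation}
Here $A,B_0,B_1\ge0$ do not depend on $y$, and $B_0\le C_0SP$. We compare the points $y_R=e^\e$ and $y_B=e^{w+\e}$, where $0<\e<\delta$.

First choose $s_0$, independently of $\e$, so that up to time $s_0$ the variable $\log y$ moves by more than $\delta$ with probability at most $\sigma/C_0^2$. By \eqref{F}, the bracket in \eqref{rep} at $y_R$ is then at most $(c+2\sigma)/(1-\sigma)$ times the bracket at $y_B$.

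Next choose $\e$. By Girsanov's theorem, for $s\le1$ the kernels $q_s$ and $k_s^i$ are comparable with those of Brownian motion on $(1,Y)$. The method of images gives
\[
q_{s_0}(y_R,\cdot)\le C\e\,q_{s_0}(y_B,\cdot),\qquad k_s^1(y_R)\le C\e\,k_s^1(y_B)\quad(s\le s_0),
\]
with $C=C(s_0,w)$. Take $C\e\le1$. Then the first two terms of \eqref{rep} are no larger at $y_R$ than at $y_B$.

It remains to bound the third term at $y_R$. The function $k_s^0(y_R)$ is bounded, independently of $\lambda$. By scaling, $S\le C\lambda^2(-S')$ for $s\ge\lambda^2$, and $-S'\ge1/(C\lambda^2)$ on $[\lambda^2,2\lambda^2]$. Also $\sqrt s\,P(s)$ is nondecreasing. Hence
\[
\int_0^{s_0}SP\,ds\le C\lambda^2\int_0^{s_0}(-S')P\,ds\le C'\lambda^2\,u(0,y_B,0),
\]
where the last inequality uses the fourth term of \eqref{rep}. Altogether
\[
u(0,y_R,0)\le\Big(\frac{c+2\sigma}{1-\sigma}+C''\lambda^2\Big)u(0,y_B,0)
\]
is attainable, with $C''$ independent of $\lambda$. The two points are a distance $w$ apart. Make a model, and let $\lambda\to0$, $\sigma\to0$ and $c\downarrow\gamma^*(w)$.
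\end{proof}

\begin{lemma}\label{diff}
Let $\varphi\ge\gamma$ be a smooth function on $[0,\infty)$, and let $w>0$ satisfy $\varphi'(w)>0$. Then $\gamma^*(w)<\varphi(w)$.
\end{lemma}

\begin{proof}
Use \eqref{cyl}, with the wall $r=\lambda$. For a harmonic function $u\ge0$ on $\{r<\lambda\}$, write $u(x)$ for its values on the axis and $U(x)$ for the mean in $z$ of its trace. Constants in this proof are independent of $\lambda$.

Run Brownian motion until it leaves $\{r<\lambda,\ |x|<w+1\}$. Let $X$ and $X'$ be its final $x$-coordinates when it starts on the axis at $0$ and at $w$. The mean exit time is $O(\lambda^2)$, and $|\nabla x|=1$, $|\Delta x|\le2$. After rescaling by $1/\lambda$, the tube near $x=0$ converges to a Euclidean cylinder. Hence
\begin{equation}\label{mom}
E|X|\ge c_1\lambda,\qquad EX^2+E(X'-w)^2+|E(X'-w)|=O(\lambda^2).
\end{equation}

Fix a small $\delta>0$. Let $\mu_R$ be the density of $X$ on the wall, multiplied by an even continuous cut-off that is $1$ for $|x|\le w-\delta$ and $0$ for $|x|\ge w-3\delta/4$. Let $\mu_B$ be the density of $X'$, multiplied by a continuous cut-off that is $1$ for $|x-w|\le\delta/4$ and $0$ for $|x-w|\ge\delta/2$. Both have mass $1-O(\lambda^2)$. We claim that
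\begin{equation}\label{two}
u(\pm w)\ge\int U(\pm x)\mu_B(x)\,dx,\qquad
u(0)\le\int U\mu_R\,dx+Ce^{-c_2/\lambda}\big(u(w)+u(-w)\big).
\end{equation}
The first inequality follows from the Poisson representation.

For the second, subtract from $u$ the Poisson integral of its trace times the first cut-off. The remainder $v$ satisfies $0\le v\le u$ and vanishes on the wall for $|x|<w-\delta$. Brownian motion from $0$ reaches $|x|=w-2\delta$ inside the tube with probability at most $Ce^{-2c_2/\lambda}$, where $c_2>0$ depends only on $w$. By Carleson's estimate, $v$ on each of these two cross-sections is at most $C$ times its value on the axis. A Harnack chain from there to $\pm w$ costs a factor $Ce^{C_1\delta/\lambda}$, with $C_1=C_1(w)$. Choosing $\delta$ with $C_1\delta\le c_2$ proves \eqref{two}.

Now put $c(x,x')=\varphi(|x-x'|)+\lambda^2$ and
\[
\bar c(x')=\int_{x>0}c(x,x')\mu_R(x)\,dx,\qquad Z=\int\frac{\mu_B}{\bar c}\,dx' .
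\]
Let $\pi$ have density $\mu_R(x)\mu_B(x')/(Z\bar c(x'))$ on $x>0$. Its first marginal is $\mu_R{\bf 1}_{x>0}$, and the second marginal of $c\pi$ is $\mu_B/Z$. Adding the mirror image of $\pi$, we see from Lemma \ref{dom}(a) that
\[
\nu(x)=\mu_R(x)-Z^{-1}\big(\mu_B(x)+\mu_B(-x)\big)
\]
is good. By Lemma \ref{dom}(b) and \eqref{two}, it is attainable that
\[
u(0)\le\big(Z^{-1}+Ce^{-c_2/\lambda}\big)\big(u(w)+u(-w)\big).
\]
By the Cauchy--Schwarz inequality, Taylor's formula and \eqref{mom},
\begin{equation}\label{gain}
\frac2Z\le\frac{2\int\bar c\,\mu_B}{(\int\mu_B)^2}=\varphi(w)-\varphi'(w)E|X|+O(\lambda^2).
\end{equation}
For small $\lambda$ this gives $2Z^{-1}+2Ce^{-c_2/\lambda}<\varphi(w)$. Making a model finishes the proof.
\end{proof}

\begin{proposition}\label{one}
We have $\gamma\equiv1$. Consequently every $\nu\in C_c(\R)$ with $\int\nu<0$ is good.
\end{proposition}

\begin{proof}
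Let $\alpha>0$. The upper semicontinuous function $\gamma(s)-\alpha e^{3s}$ tends to $-\infty$, so it attains its maximum at some $w\ge0$. Then
\[
\varphi(s)=\gamma(w)+\alpha(e^{3s}-e^{3w})\ge\gamma(s)\quad\text{for all }s\geq0 .
\]
If $w>0$, Lemmas \ref{fold} and \ref{diff} give $\gamma(w)\le\gamma^*(w)<\varphi(w)=\gamma(w)$, which is absurd. So $w=0$ and $\gamma(s)\le1+\alpha(e^{3s}-1)$. Let $\alpha\to0$.

For the last assertion we may assume $\nu^+\ne0$. Use Lemma \ref{dom}(a) with $\pi=\nu^+\otimes\nu^-/\int\nu^-$ and the constant $c=\int\nu^-/\int\nu^+>1$.
\end{proof}

{\bf Step 5. The global construction.}
Let $B$ be a closed geodesic ball in a Hadamard manifold. Outside $B$ write the metric as $dt^2+g_t$, where $t$ is the distance to $B$. Given a diffeomorphism $\Xi:\partial B\to S^2$, fix a smooth family of metrics $h_t$ with $h_t=g_t$ for $t\le1$ and $h_t=\Xi^*g_{S^2}$ for $t\ge2$.

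For large $\Lambda$, choose a smooth convex nondecreasing function $f$ with $f=1$ for $t\le0$ and
\[
f(t)=\Lambda^{-1}\sinh\Lambda(t+t_0)\quad\text{for }t\ge1/\Lambda,\qquad\text{where }f(1/\Lambda)=2 .
\]
Such an $f$ exists because $f'(1/\Lambda)>2\Lambda$.

\begin{lemma}\label{collar}
For large $\Lambda$, the metric $dt^2+f^2h_t$ is an extension of $B$. It has constant curvature $-\Lambda^2$ for $t\ge2$. On $t\le3$ it is of form (ii), with $\tau=O(1/\Lambda)$.
\end{lemma}

\begin{proof}
Only the bound $K\le-1$ for $0\le t\le2$ needs comment. Let $S$ be the shape operator of the level surfaces for $dt^2+h_t$, and let $K_t$ be the Gauss curvature of $h_t$. The new shape operator is $\tilde S=S+f'/f$. In orthonormal frames, the negative of the new curvature operator has the following entries:
\begin{itemize}
\item the radial block is $S'+S^2+f''/f+2(f'/f)S$;
\item the tangential entry is $\det\tilde S-f^{-2}K_t$;
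\item the mixed entries are the old ones divided by $f$.
\end{itemize}
For $1\le t\le2$ it follows that $K\le-\Lambda^2+O(\Lambda)$.

For $0\le t\le1$ the level surfaces are geodesic spheres of the original metric, so $S\ge1$. The radial block has increased, and
\[
\det\tilde S-f^{-2}K_t-1\ge f^{-2}(\det S-K_t-1).
\]
Thus the quadratic form $-K-1$ on bivectors dominates the old form, evaluated after dividing the tangential component by $f$. The old form is nonnegative, since every bivector in dimension three is decomposable.
\end{proof}

\begin{proposition}\label{step}
For $p,q$ in the interior of $B$ and $\e>0$, there is an extension of $B$ on which every positive harmonic function satisfies $u(p)\le(1+3\e)u(q)$.
\end{proposition}

\begin{proof}
Let $\omega_p,\omega_q$ be the harmonic measures on $\partial B$. The smooth density $\omega_p-(1+\e)\omega_q$ has negative integral, so it is negative on some disc. Identify $\partial B$ with $S^2$ so that both poles lie in this disc. Cutting off near the poles gives a smooth density $\mu$ that vanishes near them and satisfies
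\[
\mu\ge\omega_p-(1+\e)\omega_q,\qquad\int\mu<0 .
\]

Let $\theta$ be the colatitude and $z$ the longitude. Compose the identification with the twist $(\theta,z)\mapsto(\theta,z+j\cos\theta)$. By the Riemann--Lebesgue lemma, the $z$-marginal of $\mu$ tends uniformly to the constant $\frac1{2\pi}\int\mu$ as $j\to\infty$. Fix $j$ so that this marginal is everywhere negative, and call the resulting identification $\Xi$.

By Lemmas \ref{collar} and \ref{transport}, for large $\Lambda$ and any $T\in[2,3]$, every positive harmonic function on $B\cup\{t<T\}$ satisfies
\begin{equation}\label{reduce}
u(p)\le(1+2\e)u(q)+\int u(T,\cdot)\,\mu .
\end{equation}
Rescale by $\Lambda$. The end $t\ge2$ becomes the part $|\xi|\ge\rho_0$ of the cylindrical stack $\Phi=\xi_1$, where $\rho_0\to1$ as $\Lambda\to\infty$. All further changes take place in this end. After scaling back, the bound $K\le-1$ will therefore hold everywhere.

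Choose $\theta_0>0$ so that $\mu$ is supported in the band $2\theta_0<\theta<\pi-2\theta_0$. Take $\Lambda$ so large that $\arccos\rho_0<\theta_0/2$. Put $\theta_1=\pi-\theta_0$ and $e_\theta=(\sin\theta,\cos\theta)$, and fix $\rho_1\in(\rho_0,1)$. For $\theta_0\le s\le\theta_1$ and small $\delta>0$ define
\[
h(s,\xi)=\int_s^{\theta_1}\psi(\xi\cdot e_\theta-\rho_0)\,d\theta+\psi(\xi\cdot e_{\theta_1}-\rho_1)-\delta(1+s).
\]
This function is convex in $\xi$, and $\partial_sh<0$. Over the band, the initial curve $\{h(\theta_0,\cdot)=0\}$ is an arc $\Gamma$ of a circle corresponding to some $T\in(2,3)$. The initial convex set contains the disc bounded by this circle and a neighborhood of the axis. The final curve is a geodesic, and it defines a wall.

We check that the trajectories stay in $\D$. For $\alpha\in[s,\theta_1]$, the sum of the first two terms of $h(s,e_\alpha)$ has a positive lower bound independent of $s$ and $\delta$. So for small $\delta$, a zero $e_\alpha$ of $h(s,\cdot)$ has $\alpha<s$ or $\alpha>\theta_1$. At such a point all nonzero contributions to $\partial_\alpha h$ have the same sign, and hence $\partial_\alpha h\ne0$. The trajectories solve
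\[
\dot\xi=-\partial_sh\,\frac{G\nabla h}{\langle G\nabla h,\nabla h\rangle},\qquad G=\mathrm{Id}-\xi\otimes\xi .
\]
On $\{h=0\}$ this vector field is therefore smooth up to the unit circle, and tangent to it. Thus we have a sweep of $\Gamma$.

Let $\nu(x,z)$ be the image of $\mu$ on the final wall. The sweep does not change $z$, so $\int\nu(x,z)dx<0$ for every $z$. By Proposition \ref{one} and Lemma \ref{dom}(b), the condition $\iint\tr\,\nu\le0$ is attainable for each of the stacks $\Phi_n$ of Lemma \ref{sweep}. By that lemma, $\int u(T,\cdot)\mu\le0$ is attainable. So on some extension this integral is at most $\e u(q)$ for all positive harmonic $u$. Now use \eqref{reduce}.
\end{proof}

We can now finish. Let $B_0$ be the given ball, with center $o$. Choose pairs $(p_j,q_j)$ of interior points of $B_0$ so that every tail of the sequence is dense in $B_0\times B_0$.

Suppose the ball $B_{j-1}$ about $o$ has been constructed. Apply Proposition \ref{step} to it, with the pair $(p_j,q_j)$ and $\e=1/(6j)$. By compactness, the extension contains a ball $B_j\supset B_{j-1}$ about $o$, of radius at least $j$, such that
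\[
u(p_j)\le(1+1/j)\,u(q_j)\quad\text{for all positive harmonic }u\text{ on }B_j .
\]
The union $\M$ of the $B_j$ is complete and diffeomorphic to $\R^3$, and it has $K\le-1$. A positive harmonic function on $\M$ satisfies $u(p)\le u(q)$ for all $p,q\in B_0$. It is thus constant on $B_0$, and by unique continuation it is constant. \qed

\bigskip
{\bf Proof of Theorem 1.2.}

We add one operation to each stage above. Having chosen $B_j$, extend it by Lemma \ref{collar}. Alter $f$ for $t\ge3$ so that $f''\ge f$, with equality for large $t$. Then $f'^2-f^2$ is nondecreasing, so $K\le-1$ still holds, and $K\to-1$ at infinity. We may therefore enlarge $B_j$ to a ball $B(o,3R_j)$, with $R_j\ge j$, such that
\begin{equation}\label{ann}
-2\le K\le-1,\qquad0\le\Delta d\le3\qquad\text{on }\{R_j\le d\le3R_j\}.
\end{equation}
Here $d=d(o,\cdot)$.

Let $\mathcal A$ be the set of solutions on $\M\times(-\infty,T)$ whose absolute value is at most $e^{o(|t|)}$ as $t\to-\infty$, uniformly on compact sets. By interior estimates, $\mathcal A$ is closed under $\partial_t$. By the parabolic Harnack inequality, the solutions in (a) and (b) belong to $\mathcal A$.

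Let $u\in\mathcal A$ be nonnegative. The local Li--Yau estimate [LY] says that a positive ancient solution on a unit ball with $K\ge-2$ satisfies $u_t\ge-C_1u$ at the center, with $C_1$ absolute. So by \eqref{ann}, $v=u_t+C_1u$ is nonnegative on the spheres $d=2R_j$ at all times.

Let $\lambda_1>0$ be the first Dirichlet eigenvalue of $B(o,2R_j)$. On this ball,
\[
\|v_-(t)\|_2\le e^{-\lambda_1(t-s)}\|v_-(s)\|_2\to0\qquad(s\to-\infty).
\]
Hence $v$ is again a nonnegative member of $\mathcal A$. By iteration, all time derivatives of $e^{C_1t}u(x,t)$ are nonnegative. Bernstein's theorem gives measures $\nu_x\ge0$ with
\[
u(x,t)=\int_{[-C_1,\infty)}e^{\sigma t}\,d\nu_x(\sigma).
\]
The growth bound at $t=-\infty$ forces $\nu_x$ to be carried by $[0,\infty)$. It suffices to show that $\nu_x$ is carried by $\{0\}$ for almost every $x$. For then $u$ is harmonic, and Theorem 1.1 applies.

(a) By Harnack's inequality, $u(x,t)\le e^{o(t)}$ as $t\to+\infty$ for every $x$. Hence $\nu_x((0,\infty))=0$.

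(b) Fix $\sigma_0>0$ and put
\[
H(x)=\int_{[\sigma_0,\infty)}e^{\sigma t_0}\,d\nu_x(\sigma)\le u(x,t_0).
\]
Uniqueness of the Laplace transform gives $\Delta\nu_x=\sigma\nu_x$ in the sense of distributions. Hence $\Delta H\ge\sigma_0H$. Choose $a>0$ with $a^2+3a\le\sigma_0$. By \eqref{ann}, the function $b=\cosh(a(d-R_j)_+)$ satisfies $\Delta b\le\sigma_0b$ on $B(o,3R_j)$. By the maximum principle, almost everywhere on $B(o,R_j)$,
\[
H\le\frac{\sup_{d=3R_j}u(\cdot,t_0)}{\cosh(2aR_j)} .
\]
The right side tends to $0$ as $j\to\infty$. So $H=0$ almost everywhere for every $\sigma_0>0$, as required. A bounded ancient solution becomes positive when a constant is added, and is then covered by this case. \qed

\medskip
{\it Remark 2.1.} The only strict gain in the construction is the term $-\varphi'(w)E|X|$ in \eqref{gain}. It is present because, after the fold, the partner of the red particle can be chosen on whichever side that particle has moved to. With blue mass on one side only, $E|X|$ would be replaced by $EX=0$.

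\begin{thebibliography}{CFMS}
\bibitem[An]{An} A. Ancona, Convexity at infinity and Brownian motion on manifolds with unbounded negative curvature, Rev. Mat. Iberoamericana 10 (1994), 189--220.
\bibitem[A]{A} M. T. Anderson, The Dirichlet problem at infinity for manifolds of negative curvature, J. Differential Geom. 18 (1983), 701--721.
\bibitem[AS]{AS} M. T. Anderson and R. Schoen, Positive harmonic functions on complete manifolds of negative curvature, Ann. of Math. 121 (1985), 429--461.
\bibitem[ATU]{ATU} M. Arnaudon, A. Thalmaier and S. Ulsamer, Existence of non-trivial harmonic functions on Cartan--Hadamard manifolds of unbounded curvature, arXiv:0802.0966.
\bibitem[BK]{BK} I. Benjamini and G. Kozma, Nonamenable Liouville graphs, arXiv:1010.3365.
\bibitem[BO]{BO} R. L. Bishop and B. O'Neill, Manifolds of negative curvature, Trans. Amer. Math. Soc. 145 (1969), 1--49.
\bibitem[Bo]{Bo} A. Borb\'ely, The nonsolvability of the Dirichlet problem on negatively curved manifolds, Differential Geom. Appl. 8 (1998), 217--237.
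\bibitem[CFMS]{CFMS} L. Caffarelli, E. Fabes, S. Mortola and S. Salsa, Boundary behavior of nonnegative solutions of elliptic operators in divergence form, Indiana Univ. Math. J. 30 (1981), 621--640.
\bibitem[FJ]{FJ} F. T. Farrell and L. E. Jones, Negatively curved manifolds with exotic smooth structures, J. Amer. Math. Soc. 2 (1989), 899--908.
\bibitem[GW]{GW} R. E. Greene and H. Wu, Function theory on manifolds which possess a pole, Lecture Notes in Math. 699, Springer, 1979.
\bibitem[GT]{GT} M. Gromov and W. Thurston, Pinching constants for hyperbolic manifolds, Invent. Math. 89 (1987), 1--12.
\bibitem[H]{H} E. P. Hsu, Brownian motion and Dirichlet problems at infinity, Ann. Probab. 31 (2003), 1305--1319.
\bibitem[J]{J} R. Ji, The asymptotic Dirichlet problems on manifolds with unbounded negative curvature, arXiv:1401.2476.
\bibitem[LY]{LY} P. Li and S.-T. Yau, On the parabolic kernel of the Schr\"odinger operator, Acta Math. 156 (1986), 153--201.
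\bibitem[LZ]{LZ} F. Lin and Q. S. Zhang, On ancient solutions of the heat equation, Comm. Pure Appl. Math. 72 (2019), 2006--2028.
\bibitem[N]{N} R. W. Neel, Brownian motion and the Dirichlet problem at infinity on two-dimensional Cartan--Hadamard manifolds, arXiv:0912.0330.
\bibitem[O]{O} OpenAI, One-sided negative sectional curvature and the holomorphic Liouville property, preprint, 2026, github.com/openai/math.
\bibitem[SZ]{SZ} P. Souplet and Q. S. Zhang, Sharp gradient estimate and Yau's Liouville theorem for the heat equation on noncompact manifolds, Bull. London Math. Soc. 38 (2006), 1045--1053.
\bibitem[S]{S} D. Sullivan, The Dirichlet problem at infinity for a negatively curved manifold, J. Differential Geom. 18 (1983), 723--732.
\bibitem[Y]{Y} S.-T. Yau, Harmonic functions on complete Riemannian manifolds, Comm. Pure Appl. Math. 28 (1975), 201--228.
\end{thebibliography}

\end{document}
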